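\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\newcommand{\norm}[1]{\|#1\|}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sob}{\mathcal{S}}
\DeclareMathOperator{\Symp}{Symp}

\title{Energy is generically the only smooth first integral}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a symplectic manifold of any dimension, we prove that every smooth first integral of a $C^\infty$-generic Hamiltonian is functionally dependent on the energy along the compact energy levels. In the presence of a compact symmetry group, the only further integrals of a generic invariant Hamiltonian are those of Noether's theorem. For three or more degrees of freedom, the generic absence of a second integral was known in the $C^2$-topology through the closing lemma, which fails in the $C^\infty$-topology. We follow an idea used by Cardona in dimension three, that an integral allows one to push the system into resonance, and we replace resonant tori by invariant distributions obtained from the spectral theorem. The same method shows that a $C^\infty$-generic symplectomorphism of a closed manifold commutes with no non-trivial symplectic flow.
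\end{abstract}

\tableofcontents

\section{Introduction}

The search for conserved quantities is among the oldest questions of Hamiltonian dynamics. If $H$ is a function on a symplectic manifold $(W,\Omega)$ of dimension $2n$, a first integral of $H$ is a function $F$ such that $\{H,F\}=0$. Functions of $H$ are first integrals, and if $H$ is invariant under a Hamiltonian group action, so are the components of the moment map. Since Poincar\'e \cite{Po} and Fermi \cite{Fe} it has been expected that a typical system has no others. This expectation is built into statistical mechanics, where energy and momenta are taken as the only conserved parameters of an equilibrium state.

The classical non-integrability theorems deal with rigid classes of integrals. Poincar\'e excluded integrals depending analytically on a perturbation parameter, and Siegel \cite{Si} studied convergent integrals at an elliptic equilibrium; see \cite{Ko} for the theory that grew out of these works. Kruglikov and Matveev \cite{KM} excluded integrals polynomial in the momenta for generic geodesic flows. In such classes an integral is determined by its germ at a point, so one local obstruction is enough. A smooth integral, in contrast, can be supported in a thin invariant region about whose dynamics nothing is known.

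\subsection{Energy is generically the only first integral.}

Markus and Meyer \cite{MM} proved that a $C^\infty$-generic Hamiltonian is not \emph{completely} integrable, which leaves room for a smaller number of additional integrals. The standard approach to excluding a single one goes through periodic orbits, see \cite[Chapter 8]{AM}. Along a non-degenerate periodic orbit $dF$ is proportional to $dH$, so it suffices to know that such orbits are dense. Robinson's genericity theorem \cite{Ro} and the closing lemma of Pugh and Robinson \cite{PR} provide this for $C^2$-generic Hamiltonians. In the $C^\infty$-topology the approach cannot work in general, since Herman \cite{He} found open sets of Hamiltonians with no periodic orbit on an interval of compact energy levels. The generic absence of smooth integrals for arbitrary diffeomorphisms \cite{Hu} gives no information on conservative ones.

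Much more is known in low dimensions. Smooth closing lemmas hold for three-dimensional Reeb flows \cite{Ir} and for area-preserving maps of surfaces \cite{AI,CPZ,EH}, and the recent work \cite{CEP} treats hypersurfaces near rational stable ones in symplectic four-manifolds. Without any closing lemma, Cardona \cite{Ca} proved that the characteristic foliation of a $C^\infty$-generic closed hypersurface in a symplectic four-manifold has no smooth first integral. This is what allows him to show that stability is neither an open nor a generic property. His proof uses that the regular level sets of an integral are two-tori. To our knowledge, the problem has remained open for $n\geq 3$ in every topology $C^r$ with $r\geq 3$.

Our main result solves it in the smooth category. We denote by $W_H$ the union of the compact connected components of the level sets of $H$. It is an open set, equal to $W$ if $W$ is closed or $H$ is proper. The space $C^\infty(W)$ may be given either the weak or the Whitney $C^\infty$-topology.

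\begin{theorem}\label{thm:main}
Let $(W,\Omega)$ be a symplectic manifold. There is a residual set of Hamiltonians $H\in C^\infty(W)$ with the following property: every $F\in C^\infty(W)$ such that $\{H,F\}=0$ satisfies $dH\wedge dF=0$ on $W_H$.
\end{theorem}

There is no assumption on the dimension, the topology or the cohomology class of $\Omega$. The restriction to $W_H$ cannot simply be dropped: if $H$ is Whitney-close to a linear function on $\R^{2n}$, then each orbit crosses a fixed hyperplane exactly once, and $H$ has $2n-1$ independent integrals. The statement remains true when $H$ and $F$ are both taken in $C^r(W)$ with $r\geq n+2$, or both in a fixed space of analytic functions, see Theorem \ref{thm:general}.

The symmetric version of the theorem says that, generically, Noether's theorem accounts for all conservation laws.

\begin{theorem}\label{thm:noether}
Let a compact connected Lie group $K$ act on $(W,\Omega)$ with equivariant moment map $J:W\to\mathfrak{k}^*$. There is a residual set of invariant Hamiltonians $H\in C^\infty(W)^K$ with the following property. Near each point of $W_H$ at which $(H,J)$ has locally constant rank, every smooth first integral of $H$, invariant or not, is a function of $H$ and $J$.
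\end{theorem}

The points in the statement form an open and dense subset of $W_H$. Let us also say what is not proved here. We use $H+sF$ as a perturbation of $H$. For this reason the method does not apply when only a potential or a Riemannian metric may be perturbed, and it does not exclude integrals that are less regular than the class in which $H$ varies.

\subsection{Non-existence of continuous symmetries.}

Smale's twelfth problem \cite{Sm} asks whether diffeomorphisms that commute only with their own iterates are $C^r$-dense. Bonatti, Crovisier and Wilkinson solved it for $r=1$, also among symplectomorphisms \cite{BCW1,BCW2}. In higher regularity the known results, such as those of Palis and Yoccoz \cite{PY}, require hyperbolicity or low dimension. Our method settles the infinitesimal form of the symplectic problem for $r=\infty$.

\begin{theorem}\label{thm:maps}
Let $(W,\Omega)$ be a closed connected symplectic manifold, and give $\Symp(W,\Omega)$ the $C^\infty$-topology.
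\begin{enumerate}
\item A generic element of $\Symp(W,\Omega)$ preserves no non-zero smooth symplectic vector field.
\item In every Hamiltonian isotopy class, and in particular among Hamiltonian diffeomorphisms, a generic element has no non-constant smooth invariant function.
\end{enumerate}
\end{theorem}

Thus every smooth path in the symplectic centralizer of a generic symplectomorphism is constant. Hamiltonian isotopy classes are closed in $\Symp(W,\Omega)$ by \cite{On}, so they are Baire spaces. Finally, there is a version for Reeb flows.

\begin{theorem}\label{thm:Reeb}
On a closed connected cooriented contact manifold, the Reeb flow of a $C^\infty$-generic defining contact form has no non-constant smooth first integral.
\end{theorem}

This applies to star-shaped hypersurfaces in $\R^{2n}$ and to the geodesic flows of (not necessarily reversible) Finsler metrics, which correspond to an open set of contact forms on the cosphere bundle. In dimension three Theorem \ref{thm:Reeb} follows from \cite{Ir} or \cite{Ca}. In all dimensions the statement is asserted in a preprint of Oh \cite{Oh}, and we claim no priority for it. We include it because our independent proof takes only a few more lines.

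\subsection{Outline of the proof.}

The idea that we take from \cite[Section 5]{Ca} is to deform an integrable system, keeping it integrable, until it has a resonance that a generic system cannot have. There, one changes the slope of the flow on a family of invariant two-tori. KAM theory shows that the resulting twist survives among nearby integrable flows, and twist forces a torus of degenerate periodic orbits.

In any dimension, the role of a change of slope can be played by the deformation $H+sF$, which still commutes with $F$. The difficulty is that the common level sets of $H$ and $F$ are now unknown manifolds, on which we cannot find periodic orbits. We keep only one feature of a resonant torus. If $H$ and $F$ are functions of action variables and $D(u)$ is a Fourier coefficient of $u$ on an invariant torus, then
\begin{equation}\label{eq:eigen}
D(\{H,u\})=i\theta D(u),\qquad D(\{F,u\})=i\xi D(u)
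\end{equation}
for some real numbers $\theta,\xi$. Distributions $D$ satisfying \eqref{eq:eigen} exist for any two commuting volume-preserving flows, by the spectral theorem. For $s=-\theta/\xi$, such a distribution is invariant under the flow of $H+sF$. If $u$ is a first integral of $H+sF+\varepsilon G$ with $\varepsilon\neq0$, it follows that
\[
D(\{G,u\})=0,\qquad\text{whereas}\qquad D(\{G,F\})=-i\xi D(G).
\]
This is Poincar\'e's obstruction, written with invariant distributions as is customary for cohomological equations (see for instance \cite{FF}). It prevents $u$ from being too close to $F$.

The main point is a uniform estimate. We choose $G$ oscillating rapidly along the flow of $F$ and much more slowly along that of $H$. By averaging over the spectral measure of $G$, we find distributions for which $s$ is arbitrarily small while the forbidden neighborhood of $F$ \emph{does not shrink} (Propositions \ref{prop:res} and \ref{prop:obs}). This replaces the KAM step. On the other hand, a Baire argument shows that if $H$ is generic, then all nearby Hamiltonians have integrals close to $F$ (Lemma \ref{lem:persist}). The two facts contradict each other.

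\paragraph{Organization of this paper.} Section \ref{s:pre} fixes the notation and shows that the integrals of a generic Hamiltonian persist. In Section \ref{s:obs} we construct resonant distributions and derive the obstruction to persistence. Section \ref{s:maps} adapts it to diffeomorphisms and proves Theorem \ref{thm:maps}. In Section \ref{s:main} we first prove Theorems \ref{thm:main} and \ref{thm:Reeb}, and then add a symmetry group to obtain Theorem \ref{thm:noether}. The appendix contains the form of the eigenfunction expansion that we use.

\section{Preliminaries}\label{s:pre}

In this section $W$ is either a symplectic manifold of dimension $2n$ or a closed cooriented contact manifold of dimension $2n+1$, with $n\geq1$. Throughout the paper we set
\[
k=n+2,\qquad\text{so that}\qquad k-1>\tfrac12\dim W.
\]

\subsection{Brackets and invariant regions}\label{ss:brackets}

Fix a Riemannian metric on $W$, and an increasing sequence of compact codimension zero submanifolds with smooth boundary whose interiors cover $W$. We call these submanifolds \emph{domains}. If $W$ is closed, the only domain is $W$. For a domain $Q$, let $\Sob^m(Q)$ be the real Hilbert space of functions with $m$ derivatives in $L^2$, and denote its norm by $\norm{\cdot}_m$. By the Sobolev and Rellich theorems, $\Sob^{k-1}(Q)$ is a Banach algebra embedded in $C^0(Q)$, and closed balls of $\Sob^k(Q)$ are compact in $C^1(Q)$.

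We write $|j^1u|=(u^2+|du|^2)^{1/2}$. The sum of the squares of a linear functional over an orthonormal basis is its squared norm. Applying this to point evaluations, we get
\begin{equation}\label{eq:sums}
\sup_Q\sum_i e_i^2<\infty,\qquad\text{respectively}\qquad\sup_Q\sum_i|j^1e_i|^2<\infty,
\end{equation}
for an orthonormal basis $(e_i)$ of $\Sob^{k-1}(Q)$, respectively of $\Sob^k(Q)$.

In the symplectic case we define $X_H$ by $\iota_{X_H}\Omega=-dH$, and $\{H,u\}=X_Hu$. In the contact case we fix a contact form $\alpha_0$ with Reeb field $R_0$. We let $X_H$ be the contact vector field with $\alpha_0(X_H)=H$, so that $\mathcal{L}_{X_H}\alpha_0=(R_0H)\alpha_0$, and we put
\[
\{H,u\}=\alpha_0([X_H,X_u])=X_Hu-(R_0H)u.
\]
In both cases the bracket is antisymmetric, and $\{H,F\}=0$ implies $[X_H,X_F]=0$. We then say that $H$ and $F$ commute. The bracket is a bilinear expression in the one-jets of its arguments, so it defines a continuous map $\Sob^k(Q)\times\Sob^k(Q)\to\Sob^{k-1}(Q)$. By \eqref{eq:sums}, there is a constant $C_Q>0$ such that
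\begin{equation}\label{eq:HS}
\sum_i\{G,e_i\}^2\leq C_Q^2\,|j^1G|^2\qquad\text{at every point of }Q,
\end{equation}
for every $G\in C^1(Q)$ and every orthonormal basis $(e_i)$ of $\Sob^k(Q)$.

\begin{defi}
Let $H,F\in C^k(W)$ commute, with $H>0$ in the contact case. An \textbf{invariant region} of $(H,F)$ is an open set $N$, contained in some domain $Q$, on which $X_H$ and $X_F$ are complete.
\end{defi}

An invariant region carries a natural finite measure $\nu$ with positive continuous density, and two commuting unitary groups on the complex Hilbert space $L^2(N,\nu)$. In the symplectic case $\nu=|\Omega^n|$, and the groups act by composition with the flows of $X_H$ and $X_F$. In the contact case, the identities $\{H,H\}=\{F,H\}=0$ show that both flows preserve the form $\alpha=\alpha_0/H$, whose Reeb field is $X_H$, and that
\begin{equation}\label{eq:contact}
\{H,u\}=H\,X_H(u/H),\qquad\{F,u\}=H\,X_F(u/H).
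\end{equation}
We then take $\nu=H^{-2}|\alpha\wedge d\alpha^n|$, and let each flow $\phi^t$ act by $u\mapsto H\cdot((u/H)\circ\phi^t)$.

In either case, Stone's theorem gives generators $i\Theta$ and $i\Xi$, where $\Theta$ and $\Xi$ are self-adjoint and strongly commute, meaning that their spectral projections commute. By dominated convergence, the restriction to $N$ of any $u\in C^1(Q)$ belongs to the domains of both operators, and
\begin{equation}\label{eq:gen}
i\Theta u=\{H,u\},\qquad i\Xi u=\{F,u\}.
\end{equation}
The norm of $L^2(N,\nu)$ will be written $\norm{\cdot}$, with no subscript. Compact energy levels provide invariant regions as follows.

\begin{lemma}\label{lem:region}
Let $W$ be symplectic, $H\in C^r(W)$ with $k\leq r\leq\infty$, and $x\in W_H$. There is a relatively compact open neighborhood $N\subset W_H$ of $x$ that is an invariant region of $(H,F)$ for every $F\in C^k(W)$ commuting with $H$. There is also a function $\chi\in C^r(W)$, compactly supported in $N$ and equal to $1$ near $x$, that commutes with $H$. If a connected group acts on $W$ preserving $H$, then it preserves $N$ and $\chi$.
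\end{lemma}

\begin{proof}
Let $c=H(x)$. A compact component of the locally compact space $H^{-1}(c)$ is contained in a compact and relatively open subset of it. Hence $x$ has a relatively compact open neighborhood $V$ in $W$ whose boundary misses $H^{-1}(c)$. Choose $\rho>0$ with $|H-c|\geq\rho$ on $\partial V$, and let $N=V\cap\{|H-c|<\rho\}$. A path that starts in $N$ and along which $H$ is constant cannot reach $\partial V$, so it stays in a compact subset of $N$. This proves the claims about $N$. Finally, let $\chi=\chi_0(H)$ on $V$ and $\chi=0$ elsewhere, where $\chi_0$ is compactly supported in $(c-\rho,c+\rho)$ and equals $1$ near $c$.
\end{proof}

\subsection{Persistent first integrals}

Let $E$ be a topological space of $C^k$ functions on $W$ such that the restriction map $E\to C^1(Q)$ is continuous for each domain $Q$.

\begin{defi}
Let $H\in E$, and let $F\in C^k(W)$ commute with $H$. We say that $F$ \textbf{persists} in $E$ if for every domain $Q$ and every $\eta>0$ there is a neighborhood $\mathcal{U}\subset E$ of $H$ with the following property: for each $H'\in\mathcal{U}$ there is $u\in\Sob^k(Q)$ such that $\norm{u-F}_k\leq\eta$ and $\{H',u\}=0$ on $Q$.
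\end{defi}

The next lemma is an instance of the generic continuity of semicontinuous set-valued maps \cite{Fo}.

\begin{lemma}\label{lem:persist}
For $H$ outside a meager subset of $E$, every $F\in C^k(W)$ commuting with $H$ persists in $E$.
\end{lemma}

\begin{proof}
For each domain $Q$, consider the closed balls $B\subset\Sob^k(Q)$ with rational radius and center in a fixed countable dense set. Put
\[
E_B=\{H\in E\mid\{H,u\}=0\text{ on }Q\text{ for some }u\in B\}.
\]
This set is closed because $B$ is compact in $C^1(Q)$, so its boundary is nowhere dense. Let $H$ lie in none of these countably many boundaries. Given $F$, $Q$ and $\eta$, choose a ball $B$ of diameter at most $\eta$ containing $F|_Q$. Then $H$ belongs to $E_B$ and hence to its interior, which we take as $\mathcal{U}$.
\end{proof}

\section{Obstructions from resonant distributions}\label{s:obs}

The goal of this section is to show that an independent first integral cannot persist. In the first two subsections, $N$ is an open set contained in a domain $Q$, and $\nu$ is a finite measure on $N$ with positive continuous density.

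\subsection{Resonant distributions}

Let $\Theta,\Xi$ be strongly commuting self-adjoint operators on $L^2(N,\nu)$. We say that a continuous linear operator $L:\Sob^k(Q)\to\Sob^{k-1}(Q)$ has \emph{multiplier} $b$, where $b:\R^2\to\mathbb{C}$ is a Borel function, if for every $u\in\Sob^k(Q)$ the restriction $u|_N$ is in the domain of $b(\Theta,\Xi)$ and $Lu=b(\Theta,\Xi)u$ on $N$.

\begin{prop}\label{prop:res}
Let $L_0,L_1$ be operators with multipliers $b_0,b_1$. Let $G\in\Sob^k(Q)$ be in the domains of $\Theta$ and $\Xi$, with $\Xi G\neq0$. Let $\mathcal{E}$ be a separable real Hilbert space with orthonormal basis $(e_i)$, and let $\Lambda:\mathcal{E}\to\Sob^{k-1}(Q)$ be continuous and linear. Assume that
\[
\norm{\Theta G}\leq\delta\norm{\Xi G},\qquad\sum_i\norm{\Lambda e_i}^2\leq M^2\norm{\Xi G}^2
\]
for some $\delta,M>0$. Then there are real numbers $\theta,\xi$ and a continuous real-linear map $D:\Sob^{k-1}(Q)\to\mathbb{C}$ such that:
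\begin{enumerate}
\item $|\theta|<2\delta|\xi|$, and in particular $\xi\neq0$;
\item $D(G)=1$, and $D(L_ju)=b_j(\theta,\xi)D(u)$ for $j=0,1$ and all $u\in\Sob^k(Q)$;
\item $|D(\Lambda v)|\leq2M|\xi|\,\norm{v}_{\mathcal{E}}$ for all $v\in\mathcal{E}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\sigma$ be the joint spectral measure of $G$. It is a finite measure on the plane with coordinates $z=(\theta,\xi)$, and
\[
\int\theta^2d\sigma=\norm{\Theta G}^2,\qquad\int\xi^2d\sigma=\norm{\Xi G}^2.
\]
Lemma \ref{lem:app} in the appendix provides continuous maps $D_z$ that satisfy (2) for $\sigma$-almost every $z$, and such that $\int|D_z(u)|^2d\sigma\leq\norm{u}^2$ for every $u\in\Sob^{k-1}(Q)$. Define $R(z)\in[0,\infty]$ by $R(z)^2=\sum_i|D_z(\Lambda e_i)|^2$. Then $\int R^2d\sigma\leq M^2\norm{\Xi G}^2$, and therefore
\[
\int\Big(\xi^2-\frac{\theta^2}{4\delta^2}-\frac{R^2}{4M^2}\Big)d\sigma\geq\frac12\norm{\Xi G}^2>0.
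\]
The integrand is positive on a set of positive measure. Choose a point $z$ of this set at which (2) holds, and let $D=D_z$. We have $|\theta|<2\delta|\xi|$ and $R(z)<2M|\xi|$. The second inequality gives (3) by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Oscillating test functions}

To apply Proposition \ref{prop:res} we need functions $G$ for which $\delta$ is small while $M$ stays bounded.

\begin{lemma}\label{lem:test}
Let $P_0=X+c_0$ and $P_1=Y+c_1$, where $X,Y$ are continuous vector fields and $c_0,c_1$ are continuous functions on $W$. Let $S\subset N$ be compact and non-empty, and let $\varphi\in C^\infty(W)$ satisfy $X\varphi=0$ and $Y\varphi=1$ on $S$. Put $A=2\max_S|d\varphi|$. Then for every $\delta>0$ there is $G\in C_c^\infty(N)$ such that
\begin{equation}\label{eq:test}
\norm{P_0G}<\delta\norm{P_1G},\qquad\norm{j^1G}<A\norm{P_1G}.
\end{equation}
If a compact Lie group acts on $W$ preserving $S$ and $\varphi$, then $G$ can be chosen invariant.
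\end{lemma}

\begin{proof}
On a small neighborhood $U\subset N$ of $S$ we have
\[
Y\varphi>0,\qquad|X\varphi|\leq\tfrac12\delta\,Y\varphi,\qquad|d\varphi|\leq\tfrac34A\,Y\varphi.
\]
Take a non-zero $a\in C_c^\infty(U)$, invariant if a group is given, and set $G_m=m^{-1}a\cos(m\varphi)$. Up to errors that are uniformly $O(1/m)$, the functions $|P_0G_m|$, $|P_1G_m|$ and $|j^1G_m|$ are the products of $|a\sin(m\varphi)|$ with $|X\varphi|$, $Y\varphi$ and $|d\varphi|$ respectively. Since $d\varphi\neq0$ on $U$, the Riemann--Lebesgue lemma gives $\norm{P_1G_m}^2\to\frac12\norm{aY\varphi}^2>0$. Hence $G=G_m$ satisfies \eqref{eq:test} for large $m$.
\end{proof}

\subsection{Obstructions to persistence}

We return to the setting of Section \ref{ss:brackets}. What matters in the following statement is that $\eta$ does not depend on $\delta$.

\begin{prop}\label{prop:obs}
Let $N\subset Q$ be an invariant region of $(H,F)$. Suppose that $G\in C^k(W)$ satisfies \eqref{eq:test} with $P_0=\{H,\cdot\}$ and $P_1=\{F,\cdot\}$, and put $\eta=1/(4C_QA)$. Then there is $s\in(-2\delta,2\delta)$ such that, for every $\varepsilon\neq0$, the equation
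\begin{equation}\label{eq:pert}
\{H+sF+\varepsilon G,u\}=0\quad\text{on }Q
\end{equation}
has no solution $u\in\Sob^k(Q)$ with $\norm{u-F}_k\leq\eta$.
\end{prop}

\begin{proof}
By \eqref{eq:gen}, the operators $L_0=\{H,\cdot\}$ and $L_1=\{F,\cdot\}$ have multipliers $i\theta$ and $i\xi$. Take $\mathcal{E}=\Sob^k(Q)$ and $\Lambda u=\{G,u\}$. By \eqref{eq:HS} and \eqref{eq:test},
\[
\norm{\Theta G}<\delta\norm{\Xi G},\qquad\sum_i\norm{\Lambda e_i}^2\leq C_Q^2\norm{j^1G}^2\leq C_Q^2A^2\norm{\Xi G}^2.
\]
Let $\theta,\xi,D$ be given by Proposition \ref{prop:res} with $M=C_QA$, and set $s=-\theta/\xi$. Then $|s|<2\delta$, and
\[
D(\{H+sF,u\})=i(\theta+s\xi)D(u)=0\qquad\text{for all }u\in\Sob^k(Q).
\]
If $u$ solves \eqref{eq:pert}, applying $D$ to that equation gives $D(\{G,u\})=0$. On the other hand,
\[
D(\{G,F\})=-D(\{F,G\})=-i\xi D(G)=-i\xi.
\]
Subtracting and using item (3) of Proposition \ref{prop:res}, we obtain
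\[
|\xi|=|D(\{G,u-F\})|\leq2C_QA\,|\xi|\,\norm{u-F}_k.
\]
Thus $\norm{u-F}_k\geq2\eta$.
\end{proof}

\section{Generic absence of symmetries of symplectomorphisms}\label{s:maps}

In this section $(W,\Omega)$ is closed and connected, $N=Q=W$ and $\nu=|\Omega^n|$. The relation $\iota_Y\Omega=-\beta$ identifies the symplectic vector fields $Y$ preserved by a symplectomorphism $f$ with the closed one-forms $\beta$ such that $f^*\beta=\beta$. Let $\mathcal{Z}$ be the Hilbert space of closed one-forms with $k$ derivatives in $L^2$. Its closed balls are compact in the $C^1$-topology. As in \eqref{eq:HS}, there is $C>0$ such that
\begin{equation}\label{eq:HSforms}
\sum_ie_i(X_G)^2\leq C^2|j^1G|^2
\end{equation}
pointwise, for every smooth $G$ and every orthonormal basis $(e_i)$ of $\mathcal{Z}$.

\subsection{Destroying an invariant closed form}

The following is the discrete-time counterpart of Proposition \ref{prop:obs}.

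\begin{prop}\label{prop:obsmaps}
Let $f\in\Symp(W,\Omega)$ preserve a smooth closed one-form $\beta\not\equiv0$, and let $\phi^t$ be the flow of the corresponding field $Y$. There is $\eta>0$ with the following property. For every $\delta>0$ there are $s\in(-2\delta,2\delta)$ and a Hamiltonian flow $\psi^t$ such that, for all sufficiently small $\varepsilon>0$, the map $\psi^\varepsilon\circ f\circ\phi^s$ preserves no $\beta'\in\mathcal{Z}$ with $\norm{\beta'-\beta}_k\leq\eta$.
\end{prop}

\begin{proof}
Let $i\Xi$ generate the unitary group $u\mapsto u\circ\phi^t$. Write the unitary operator $u\mapsto u\circ f$ as $e^{i\Theta}$, using the branch of the argument with values in $(-\pi,\pi]$. Since $f$ commutes with $\phi^t$, the operators $\Theta$ and $\Xi$ strongly commute. The operators $L_0u=u\circ f$ and $L_1u=Yu$ have multipliers $e^{i\theta}$ and $i\xi$.

Choose a point $x$ and a function $\varphi$ with $Y\varphi(x)=1$. Put $A=2|d\varphi(x)|$ and $\eta=1/(4CA)$. Given $\delta$, Lemma \ref{lem:test} with $S=\{x\}$, $X=0$, $c_0=\pi$ and $c_1=0$ provides a smooth function $G$ such that
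\[
\norm{\Theta G}\leq\pi\norm{G}<\delta\norm{\Xi G},\qquad\norm{j^1G}<A\norm{\Xi G}.
\]
Let $\psi^t$ be the flow of $X_G$. By \eqref{eq:HSforms}, Proposition \ref{prop:res} applies with $\mathcal{E}=\mathcal{Z}$, $\Lambda\gamma=\gamma(X_G)$ and $M=CA$. We obtain $\theta,\xi,D$, and we set $s=-\theta/\xi$ and $f_s=f\circ\phi^s$.

If $u$ is smooth, the function $y(t)=D(u\circ\phi^t)$ solves $y'=i\xi y$. Therefore
\begin{equation}\label{eq:inv}
D(u\circ f_s)=e^{i(\theta+s\xi)}D(u)=D(u).
\end{equation}
By density, this holds for all $u\in\Sob^{k-1}(W)$.

Suppose that there is a sequence of positive numbers $\varepsilon_m\to0$ such that $\psi^{\varepsilon_m}\circ f_s$ preserves some $\beta_m\in\mathcal{Z}$ with $\norm{\beta_m-\beta}_k\leq\eta$. As $\beta_m$ is closed and of class $C^1$, Cartan's formula gives
\[
(\psi^{\varepsilon_m})^*\beta_m=\beta_m+\varepsilon_m\,dw_m,\qquad w_m=\frac1{\varepsilon_m}\int_0^{\varepsilon_m}\beta_m(X_G)\circ\psi^t\,dt.
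\]
The functions $w_m$ are bounded in $\Sob^k(W)$. We evaluate the identity $f_s^*(\beta_m+\varepsilon_mdw_m)=\beta_m$ on the field $Y$, which is preserved by $f_s$, and find
\[
\big(\beta_m(Y)+\varepsilon_mYw_m\big)\circ f_s=\beta_m(Y).
\]
By \eqref{eq:inv} it follows that $0=D(Yw_m)=i\xi D(w_m)$, and so $D(w_m)=0$.

Along a subsequence, $\beta_m$ converges in $C^1$ to some $\beta'\in\mathcal{Z}$ with $\norm{\beta'-\beta}_k\leq\eta$. Then $w_m$ converges to $\beta'(X_G)$ uniformly and, being bounded in $\Sob^{k-1}(W)$, also weakly in that space. Hence $D(\Lambda\beta')=0$. But $\Lambda\beta=\beta(X_G)=-YG$, so that $D(\Lambda\beta)=-i\xi$. We conclude that
\[
|\xi|=|D(\Lambda(\beta'-\beta))|\leq2CA\,|\xi|\,\eta=\tfrac12|\xi|,
\]
which is impossible since $\xi\neq0$.
\end{proof}

\subsection{Continuous symmetries are meager}

\begin{proof}[Proof of Theorem \ref{thm:maps}]
Let $E$ be either $\Symp(W,\Omega)$ or a Hamiltonian isotopy class. For a closed ball $B\subset\mathcal{Z}$, let $E_B$ be the set of elements of $E$ that preserve some form in $B$. It is closed, since $B$ is compact in $C^1$. Let $B$ run over the balls with rational radius and center in a countable dense set. The maps lying in none of the boundaries $\partial E_B$ form a residual subset of $E$. Let $f$ be one of them.

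Suppose that $f$ preserves a smooth closed form $\beta\not\equiv0$, assumed exact if $E$ is a Hamiltonian isotopy class. Let $\eta$ be given by Proposition \ref{prop:obsmaps}, and choose a ball $B\ni\beta$ in our family with diameter at most $\eta$. Then $f$ belongs to the interior $\mathcal{U}$ of $E_B$. The maps $f\circ\phi^s$ belong to $E$, and we fix $\delta$ so that they belong to $\mathcal{U}$ for $|s|<2\delta$. For the number $s$ and the flow $\psi^t$ of the proposition, and for small $\varepsilon>0$, the map $\psi^\varepsilon\circ f\circ\phi^s$ lies in $\mathcal{U}$ but not in $E_B$. This contradiction proves the first item. It also proves the second one, because the differential of a non-constant invariant function is a non-zero invariant exact form.
\end{proof}

\section{Energy is the only first integral}\label{s:main}

We now prove the results about flows, treating first the case without symmetries.

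\subsection{Proof without a symmetry group}

Theorem \ref{thm:main} is the case $E=C^\infty(W)$ of the next statement.

\begin{theorem}\label{thm:general}
Let $(W,\Omega)$ be a symplectic manifold of dimension $2n$, and let $E$ be one of the following spaces:
\begin{itemize}
\item[(a)] $C^r(W)$ with $n+2\leq r\leq\infty$, with the weak or the Whitney $C^r$-topology;
\item[(b)] a Fr\'echet space continuously and densely embedded in $C^{n+2}(W)$, the latter having the weak topology.
\end{itemize}
For a residual set of $H\in E$, every $F\in E$ commuting with $H$ satisfies $dH\wedge dF=0$ on $W_H$.
\end{theorem}

An example of (b) is the space of real entire functions on $\R^{2n}$. Another is the space of real functions on $T^n\times B^n$, with $B^n$ an open ball, that have a bounded holomorphic extension to a complex neighborhood of fixed width.

\begin{proof}
By Lemma \ref{lem:persist}, we may assume that all functions commuting with $H$ persist in $E$. Suppose that $F\in E$ commutes with $H$ and that $dH\wedge dF\neq0$ at some $x\in W_H$. Take $N$ and $\chi$ from Lemma \ref{lem:region}, and a domain $Q\supset N$. In case (a) we replace $F$ by $\chi F$, which commutes with $H$, has compact support and agrees with $F$ near $x$. In both cases $s\mapsto H+sF$ is then a continuous path in $E$.

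Since $X_H(x)$ and $X_F(x)$ are independent, there is a smooth function $\varphi$ with $X_H\varphi(x)=0$ and $X_F\varphi(x)=1$. We make the following choices, in this order.
\begin{enumerate}
\item Put $A=2|d\varphi(x)|$ and $\eta=1/(4C_QA)$.
\item By persistence, choose an open neighborhood $\mathcal{U}\subset E$ of $H$ each of whose elements commutes on $Q$ with some $u$ such that $\norm{u-F}_k\leq\eta$.
\item Choose $\delta>0$ such that $H+sF\in\mathcal{U}$ for $|s|<2\delta$.
\item By Lemma \ref{lem:test} with $S=\{x\}$, choose $G\in C_c^\infty(N)$ satisfying \eqref{eq:test} for $P_0=\{H,\cdot\}$ and $P_1=\{F,\cdot\}$. These inequalities are open in $C^1(Q)$, so in case (b) we can replace $G$ by an element of $E$ that satisfies them.
\end{enumerate}
Let $s$ be given by Proposition \ref{prop:obs}. As $H+sF\in\mathcal{U}$, we have $H+sF+\varepsilon G\in\mathcal{U}$ for small $\varepsilon\neq0$. The conclusion of the proposition contradicts the choice of $\mathcal{U}$.
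\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Reeb}]
The contact forms defining the given cooriented structure are the forms $\alpha=\alpha_0/H$, with $H$ in the open set $E\subset C^\infty(W)$ of positive functions. Let $H$ lie outside the meager set of Lemma \ref{lem:persist}, and suppose that the Reeb field $X_H$ has a non-constant smooth first integral $g$. By \eqref{eq:contact}, the function $F=gH$ commutes with $H$. The field $X_F$ preserves $\alpha$ and satisfies $\alpha(X_F)=g$, so $\iota_{X_F}d\alpha=-dg$. At a point $x$ where $dg\neq0$, the vectors $X_H$ and $X_F$ are therefore independent. The choices (1)--(4) above, with $N=Q=W$, lead to the same contradiction with Proposition \ref{prop:obs}.
\end{proof}

\subsection{Adding a symmetry group}

Let $K$ and $J$ be as in Theorem \ref{thm:noether}, and let $E=C^\infty(W)^K$. This is a weakly closed subspace of $C^\infty(W)$, hence a Baire space for both topologies \cite[Chapter 2, Section 4]{Hi}. For the rest of the section we fix $H\in E$ outside the meager set of Lemma \ref{lem:persist}. All smooth first integrals of $H$, invariant or not, then persist in $E$. We write $O_x\subset T_xW$ for the tangent space to the orbit of $x$, which is spanned by the Hamiltonian vector fields of the components of $J$.

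We use two standard consequences of the slice theorem for a smooth $K$-manifold $Z$, see \cite[Chapter 2]{DK}.
\begin{itemize}
\item[(S1)] The stabilizer of a point near $z$ is conjugate to a subgroup of the stabilizer of $z$. Hence, for a continuous map $\Phi:W\to Z$, the orbit type of $\Phi(x)$ is locally constant on an open and dense subset of $W$. Indeed, in any open set one can choose $x$ minimizing first the dimension and then the number of components of the stabilizer of $\Phi(x)$.
\item[(S2)] Near $z$, the points with the same orbit type as $z$ form a submanifold. A vector at $z$ tangent to this submanifold is annihilated by the differentials of all invariant smooth functions on $Z$ if and only if it is tangent to the orbit.
\end{itemize}
Let $W_0\subset W$ be the open and dense set on which the orbit type is locally constant. We deal first with invariant integrals.

\begin{lemma}\label{lem:invint}
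If $F$ is an invariant smooth first integral of $H$, then $X_F(x)\in\R X_H(x)+O_x$ for every $x\in W_H\cap W_0$.
\end{lemma}

\begin{proof}
Otherwise there is a covector at $x$ that vanishes on $\R X_H(x)+O_x$ and takes the value $1$ on $X_F(x)$. By (S2), it is the differential of an invariant function $\varphi$. The functions $X_H\varphi$ and $X_F\varphi$ are invariant, so they equal $0$ and $1$ on the whole orbit $S=K\cdot x$. We repeat the proof of Theorem \ref{thm:general}(a) with this set $S$ and with $A=2\max_S|d\varphi|$. The function $\chi F$ is invariant by Lemma \ref{lem:region}, and $G$ can be chosen invariant by Lemma \ref{lem:test}. All the perturbations thus belong to $E$, and we reach the same contradiction.
\end{proof}

A non-invariant integral cannot be added to $H$ without leaving $E$. We control such integrals by a simpler obstruction.

\begin{lemma}\label{lem:central}
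Let $F$ and $I$ be smooth first integrals of $H$, with $I$ invariant. Then $\{I,F\}=0$ on $W_H$.
\end{lemma}

\begin{proof}
Let $x\in W_H$, take $N$ and $\chi$ from Lemma \ref{lem:region}, and let $Q\supset N$ be a domain. Replacing $I$ by $\chi I$, we may assume that $I$ has compact support in $N$. By the Jacobi identity $w=\{I,F\}$ is a first integral of $H$, and it also has compact support in $N$. Integration by parts gives $\int w\{H,u\}\,\Omega^n=0$ for every $u\in C^1(Q)$. Hence every solution of $\{H+\varepsilon I,u\}=0$ on $Q$, with $\varepsilon\neq0$, satisfies
\[
\int w\{I,u\}\,\Omega^n=0.
\]
Since $F$ persists in $E$, there are such solutions arbitrarily close to $F$ in $C^1(Q)$. In the limit we get $\int w^2\,\Omega^n=0$, so $w(x)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:noether}]
Let $W'\subset W_H$ be the open set on which $(H,J)$ has locally constant rank. By the constant rank theorem, it suffices to show that every smooth first integral $F$ satisfies
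\begin{equation}\label{eq:goal}
X_F(x)\in\R X_H(x)+O_x\qquad\text{for all }x\in W'.
\end{equation}
The translates of $F$ by $K$ are first integrals, and so are their averages against matrix coefficients of $K$. By the Peter--Weyl theorem, $F$ is a limit of such averages in the weak $C^1$-topology. We can therefore assume that the translates of $F$ span a finite-dimensional space.

Let $\mathcal{V}$ be spanned by these translates, by $H$ and by the components of $J$. It is a finite-dimensional representation of $K$ consisting of first integrals, and the evaluation map $\Phi:W\to\mathcal{V}^*$ is equivariant. The spaces $\R X_H(x)+O_x$ form a vector bundle over each component of $W'$, so it is enough to check \eqref{eq:goal} on a dense subset. By (S1), we may then assume that $x\in W_0$ and that the orbit type of $\Phi$ is constant near $x$.

Consider the following subspaces of $T_xW$:
\[
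P=\{X_v(x)\mid v\in\mathcal{V}\},\qquad P_0=\{X_{h\circ\Phi}(x)\mid h\in C^\infty(\mathcal{V}^*)^K\}.
\]
We denote symplectic orthogonals by a superscript $\Omega$. We have $O_x\subset P$ and $\ker d\Phi_x=P^\Omega$. By (S2), a vector is annihilated by the differentials of all the functions $h\circ\Phi$ exactly when its image under $d\Phi_x$ is tangent to the orbit of $\Phi(x)$. By equivariance, this tangent space is $d\Phi_x(O_x)$. Hence
\[
P_0^\Omega=P^\Omega+O_x,\qquad\text{that is,}\qquad P_0=P\cap O_x^\Omega.
\]
The functions $h\circ\Phi$ are invariant first integrals, so Lemma \ref{lem:central} gives $P\subset P_0^\Omega=P^\Omega+O_x$. Since $O_x\subset P$, we deduce that
\[
P=(P\cap P^\Omega)+O_x\subset(P\cap O_x^\Omega)+O_x=P_0+O_x.
\]
Finally, $P_0\subset\R X_H(x)+O_x$ by Lemma \ref{lem:invint}. As $X_F(x)\in P$, this proves \eqref{eq:goal}.
\end{proof}

\appendix

\section{Joint eigendistributions of commuting operators}

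The following lemma is a version of the classical expansion in generalized eigenfunctions of Gelfand--Kostyuchenko and Berezanskii, see \cite{Be}. We give the proof because it is essential for us that the exceptional set in item (3) does not depend on $u$.

\begin{lemma}\label{lem:app}
Let $N$ be an open set contained in a domain $Q$, let $\nu$ be a finite measure on $N$, and let $\Theta,\Xi$ be strongly commuting self-adjoint operators on $L^2(N,\nu)$. Let $G\in\Sob^{k-1}(Q)$, and let $\sigma$ be its joint spectral measure on $\R^2$. There are continuous real-linear maps $D_z:\Sob^{k-1}(Q)\to\mathbb{C}$, for $z\in\R^2$, such that:
\begin{enumerate}
\item for every $u\in\Sob^{k-1}(Q)$ the function $z\mapsto D_z(u)$ is Borel, and $\int|D_z(u)|^2d\sigma\leq\norm{u}^2$;
\item $D_z(G)=1$ for $\sigma$-almost every $z$;
\item if $L$ has multiplier $b$, then for $\sigma$-almost every $z$ the identity $D_z(Lu)=b(z)D_z(u)$ holds for all $u\in\Sob^k(Q)$.
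\end{enumerate}
\end{lemma}

\begin{proof}
By the spectral theorem, $c\mapsto c(\Theta,\Xi)G$ is an isometry from $L^2(\sigma)$ onto a closed subspace of $L^2(N,\nu)$ that reduces the joint spectral projections. Let $T:L^2(N,\nu)\to L^2(\sigma)$ be the orthogonal projection onto this subspace followed by the inverse isometry. Then $\norm{T}\leq1$ and $TG=1$. Moreover, $T(b(\Theta,\Xi)u)=b\cdot Tu$ for every $u$ in the domain of $b(\Theta,\Xi)$.

Let $(e_i)$ be an orthonormal basis of $\Sob^{k-1}(Q)$, and fix Borel representatives of the functions $Te_i$. By \eqref{eq:sums} and the finiteness of $\nu$,
\[
\int\sum_i|Te_i|^2d\sigma\leq\sum_i\norm{e_i}^2<\infty.
\]
Hence $\sum_i|Te_i(z)|^2$ is finite for almost every $z$. For these $z$, the formula
\[
D_z\Big(\sum_ic_ie_i\Big)=\sum_ic_i\,Te_i(z)
\]
defines a continuous map, and we put $D_z=0$ for the others. For a fixed $u=\sum_ic_ie_i$, the partial sums on the right converge to $D_z(u)$ almost everywhere and to $Tu$ in $L^2(\sigma)$. Thus $D_z(u)=Tu(z)$ almost everywhere. This gives (1) and (2). It also gives the identity in (3) for each fixed $u$, outside a null set depending on $u$. We discard the union of these null sets over a countable dense subset of $\Sob^k(Q)$. For every remaining $z$, both sides of the identity are continuous in $u\in\Sob^k(Q)$ and agree on a dense set, so they agree everywhere.
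\end{proof}

\end{document}
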